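\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\define}[1]{\textit{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hR}{{}^*\mathbb{R}}
\newcommand{\haar}{\mathrm{m}}
\newcommand{\corr}{\mathsf{c}}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Cubes in Cartesian Powers of Quasirandom Groups}
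\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a dense subset of the $d$-th Cartesian power of a large non-cyclic finite simple group contains, for almost every $g$, a positive proportion of the cubes $\{x_1,gx_1\}\times\dots\times\{x_d,gx_d\}$.
This is deduced from a theorem on $d$ commuting measure-preserving actions of an arbitrary quasirandom group, which says that correlations along cubes are essentially independent of $g$.
We also show that the random lower bound, known for corners in dimension two, fails in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ is \define{$D$-quasirandom} if all of its non-trivial irreducible complex representations have dimension at least $D$.
Gowers~\cite{Gow08} showed that, when $D$ is large, a dense subset of $G$ contains the expected number of pairs $\{x,gx\}$ for almost every $g$.
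Nothing of the kind holds in abelian groups, and one is led to ask whether the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FK78} can be strengthened in the same way.
That theorem is equivalent to the presence, for every $d$, of axis-parallel cubes in dense subsets of $\Z^d$.
The corresponding configuration in $G^d$ is the \define{cube of side $g$}
\begin{equation}
\label{eqn:cube}
\{x_1,gx_1\}\times\dots\times\{x_d,gx_d\}.
\end{equation}
By passing to an abelian subgroup, Austin~\cite[Theorem~A]{Aus16} found a cube of side $g\ne1$ in any dense subset of $G^d$ when $G$ is large.
As he points out, this reaches only a few sides.

For certain subsets of the cube much more is known.
Bergelson, Robertson and Zorin-Kranich~\cite{BRZ17} considered the triangles $\{(x,y),(gx,y),(gx,gy)\}$ over a class of quasirandom groups containing the non-cyclic finite simple groups, and proved that a dense set contains many of them for a syndetic set of $g$.
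They conjectured the same for almost every $g$.
This was proved by Austin~\cite[Theorem~C]{Aus16}, and Zorin-Kranich~\cite{Zor17} extended it to the chains of vertices $(gx_1,\dots,gx_j,x_{j+1},\dots,x_d)$, $0\le j\le d$.
For chains the van der Corput trick can be iterated, because any two vertices differ by an action of $G$.
Austin also treated one configuration that is not a chain.

\begin{theorem}[{\cite[Theorem~B]{Aus16}}]
\label{thm:austin}
Let $G$ be $D$-quasirandom and let $A\subset G^2$ have density $\alpha$.
For all but a proportion $2\sqrt3D^{-1/4}/\epsilon$ of $g\in G$, at least $(\alpha^3-\epsilon)|G|^2$ of the corners $\{(x,y),(gx,y),(x,gy)\}$ lie in $A$.
\end{theorem}

To our knowledge, no result for almost every side has been available for squares, or for corners in three dimensions, even over $\SL(2,\F_p)$.
In this paper we treat the whole cube in every dimension.
Recall that a group is \define{quasisimple} if it is perfect and is simple modulo its centre.
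All non-cyclic finite simple groups are quasisimple, and so are all but two of the groups $\SL(n,\F_q)$ with $n\ge2$.

\begin{theorem}
\label{thm:cubes}
For every $d$ and every $\alpha>0$ there is $\delta>0$ with the following property.
If $\epsilon>0$, if $G$ is a finite quasisimple group that is large enough in terms of $d,\alpha,\epsilon$, and if $A\subset G^d$ has density at least $\alpha$, then for all but at most $\epsilon|G|$ elements $g$ there are at least $\delta|G|^d$ points $x$ for which the cube \eqref{eqn:cube} lies in $A$.
\end{theorem}

The proof is dynamical.
Let $T_1,\dots,T_d$ be commuting measure-preserving actions of $G$ on a probability space $(\Omega,\mu)$, and put $T_I^g=\prod_{i\in I}T_i^g$ for $I\subset\{1,\dots,d\}$.
A \define{cube correlation} of dimension $d$ is a function on $G$ of the form
\begin{equation}
\label{eqn:correlation}
\corr(g)=\int\prod_{I\subset\{1,\dots,d\}}f_I\circ T_I^g\intd\mu
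\end{equation}
with measurable $f_I:\Omega\to[-1,1]$.
Most of our work goes into the next result, which holds for all quasirandom groups.
We write $\E$ for averages over finite sets.

\begin{theorem}
\label{thm:constant}
For every $d$ and every $\epsilon>0$ there is $D$ such that $\E_g|\corr(g)-\E\corr|^2\le\epsilon$ for every cube correlation $\corr$ of dimension $d$ on every finite $D$-quasirandom group.
\end{theorem}

It then remains to bound the mean from below.

\begin{theorem}
\label{thm:mean}
For every $d$ and every $\alpha>0$ there is $\delta>0$ such that the following holds in all sufficiently large finite quasisimple groups.
If the $f_I$ in \eqref{eqn:correlation} are indicator functions and $\corr(g_0)\ge\alpha$ for some $g_0$, then $\E\corr\ge\delta$.
\end{theorem}

For quasisimple groups this answers, in every dimension, Austin's question \cite[Question~2]{Aus16} of whether dense sets contain a positive proportion of all corners.
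We do not know whether Theorem~\ref{thm:mean}, and with it Theorem~\ref{thm:cubes}, holds for all quasirandom groups.
Our argument also gives no explicit value for $D$ in Theorem~\ref{thm:constant}.

The results of \cite{BRZ17,Aus16} are proved by replacing each function with its conditional expectation on a join of invariant $\sigma$-algebras.
For corners this predicts the lower bound $\alpha^{d+1}$ in dimension $d$.
The prediction is false, because linear groups satisfy identities that these $\sigma$-algebras do not detect.

\begin{theorem}
\label{thm:cramer}
Let $G=\SL(2,\F_p)$ with $p\to\infty$.
There is $A\subset G^3$ of density $\frac12+o(1)$ such that, for all but $o(|G|)$ elements $g$, the proportion of corners $\{(x,y,z),(gx,y,z),(x,gy,z),(x,y,gz)\}$ that lie in $A$ is $\frac1{16}-\frac1{1728}+o(1)$.
\end{theorem}

We remark also that recurrence along abelian subgroups does not, in general, yield a positive proportion of sides.
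Indeed, the counting form of Szemer\'edi's theorem fails in arbitrary finite groups.

\begin{proposition}
\label{prop:noCounting}
For every $\epsilon>0$ there are a finite group $G$ and a set $A\subset G$ of density $\frac12$ that contains a progression $\{x,gx,\dots,g^4x\}$ for at most $\epsilon|G|$ elements $g$.
\end{proposition}

In view of Theorem~\ref{thm:cramer} we make no attempt to find characteristic factors, and study $\corr$ itself as a function on $G$.
On every coset of every cyclic subgroup it is controlled by a Gowers norm.
It follows that its frequencies along a left translation form a function $\xi$ that is approximately polynomial along every right translation.
Using a structure theorem of Manners~\cite{Man18} we differentiate $\xi$, and find that the derivative lies in a linear representation of $G$ in which a fixed power of every element is unipotent.
Zelmanov's theorem on Engel Lie algebras~\cite{Zel88} then forces the representation to be trivial, and $\xi$ to be constant on a large set.
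This allows us to lower the degree of the Gowers norm.
Degree lowering is an idea of Peluse~\cite{Pel19} and Peluse and Prendiville~\cite{PP24}, and our use of two commuting translations is modelled on the concatenation theorems of Tao and Ziegler~\cite{TZ16}.
The classification of finite simple groups enters through work of Larsen, Shalev and Tiep~\cite{LS16,LST19} and through standard facts on automorphism groups and Schur multipliers.

Section~\ref{sec:ultra} collects what we need about ultraproducts.
Derivatives are constructed in Section~\ref{sec:derivatives}, and approximate polynomials are studied in Sections~\ref{sec:approximate} and~\ref{sec:rigidity}.
Theorem~\ref{thm:constant} is proved in Section~\ref{sec:constancy} and the remaining results in Section~\ref{sec:combinatorics}.
A character estimate is left to the appendix.

\section{Ultra quasirandom groups}
\label{sec:ultra}

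In Sections~\ref{sec:ultra}--\ref{sec:constancy} and the appendix, $G$ is a non-principal ultraproduct of non-trivial finite $D_n$-quasirandom groups with $D_n\to\infty$, and $D$ is the infinite number defined by the $D_n$.
An object is \define{internal} if it is an ultraproduct, and a set is \define{hyperfinite} if it is an ultraproduct of finite sets.
We write $\hR$ for the ultrapower of $\R$, $\st$ for the standard part, and $a\approx b$ when $a-b$ is infinitesimal.
Integers are standard unless they range over $K={}^*\Z/|G|\,{}^*\Z$.
In particular, the \define{orbit} of $y$ under a permutation $\tau$ is the countable set $\{\tau^ny:n\in\Z\}$.

A hyperfinite set carries an internal average $\E$ and a Loeb measure $\haar$.
We use three standard facts (see \cite{Cut83,BT14}): every measurable set differs from an internal set by a null set, Fubini's theorem holds on products of hyperfinite sets, and any countable cover of an internal set by internal sets has a finite subcover.

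Gowers's inequality~\cite{Gow08} gives
\begin{equation}
\label{eqn:gowers}
\E_y|\E_zf(z)f'(zy)-\E f\,\E f'|^2\approx0
\end{equation}
for bounded internal functions $f,f'$ on $G$.
Hence $x$, $y$ and $xy$ are jointly independent when $(x,y)$ is uniform in $G^2$.

An internal random element $k$ of $G$ is \define{mixing} if $\|\E\rho(k)\|\approx0$ for every non-trivial internal irreducible unitary representation $\rho$.
In that case, if $z$ is uniform in $G$ and independent of $k$, then
\begin{equation}
\label{eqn:mixing}
\mathbb{P}(z\in E,\ zk\in E')=\haar(E)\haar(E')
\end{equation}
for all measurable $E,E'\subset G$.
When the law of $k$ is invariant under conjugation, $\E\rho(k)$ is a scalar, so only its normalized trace needs to be estimated.
The following result is proved in the appendix.

\begin{proposition}
\label{prop:class}
There is $h\in G$ such that $\chi(h^j)/\chi(1)\approx0$ for every integer $j\ne0$ and every non-trivial internal irreducible character $\chi$.
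\end{proposition}

Fix such an $h$.
Let $C_j$ be the conjugacy class of $h^j$ and put $C=C_1$.

\begin{lemma}
\label{lem:mixing}
If $i,j\ne0$ and $a\in C_i$, $b\in C_j$ are uniform and independent, then $a$, $ab$ and $a^{-1}b^{-1}ab$ are mixing.
\end{lemma}
\begin{proof}
Only the commutator needs an argument.
Let $\rho$ be non-trivial and irreducible, with normalized character $t$.
Conjugation by $\rho$ has no invariant vectors among the traceless matrices.
So $\E_b\rho(b^{-1}ab)-t(a)$ has infinitesimal normalized Hilbert--Schmidt norm, and $\E_bt(a^{-1}b^{-1}ab)\approx|t(a)|^2\approx0$.
\end{proof}

A value of an internal function is \define{popular} if it is attained on a set of positive measure.
There are at most countably many popular values.

\begin{lemma}
\label{lem:popular}
Let $\xi,\xi'$ be internal functions on internal subsets of $G$, let $k$ be mixing, and let $z$ be uniform and independent of $k$.
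Almost surely, if $\xi(z)$ and $\xi'(zk)$ are defined and equal, then $\xi(z)$ is a popular value of $\xi$.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$.
The values that $\xi$ attains with density at most $\epsilon$ can be divided into finitely many internal sets $V_i$ with $\haar(\xi^{-1}V_i)\le2\epsilon$.
By \eqref{eqn:mixing}, the probability that $\xi(z)$ and $\xi'(zk)$ lie in the same $V_i$ is at most $2\epsilon$.
\end{proof}

\section{Derivatives}
\label{sec:derivatives}

In this section we define a derivative that applies to bracket polynomials.
Put $\V=\hR\otimes_\Q\R$, a real vector space through the second factor, and identify $\hR$ with $\hR\otimes1$.
Elements of $\hR$ that are linearly independent over $\Q$ are independent over $\R$ in $\V$.
The reason for this choice is that
\[
n\mapsto\beta\{\theta n\}\otimes1-\beta\otimes\st\{\theta n\}
\]
is additive for all $\beta,\theta\in\hR$, although $n\mapsto\beta\{\theta n\}$ is not.

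\begin{definition}
A \define{section} on a hyperfinite set $Y$ is a map $Y\to\V$ of the form $\sum_i\xi_i\otimes b_i$, with countably many internal $\xi_i:Y\to\hR$ and measurable $b_i:Y\to\R$, only finitely many $b_i$ being non-zero at each point.
Sections that agree almost everywhere are identified.
\end{definition}

Given finitely many sections, $Y$ splits into countably many measurable pieces, on each of which the sections are measurable combinations of finitely many internal functions with $\Q$-independent values.
Thus the space of linear relations among their values depends measurably on the point.
In particular, if a section lies pointwise in the span of countably many others, the coefficients may be chosen measurably.

\begin{lemma}
\label{lem:invariantSection}
If $\psi$ is a section on $G$, $k$ is mixing, and $\psi(zk)=\psi(z)$ almost surely, then $\psi$ is constant.
\end{lemma}
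\begin{proof}
Let $U(z)$ be the smallest $\Q$-subspace of $\hR$ with $\psi(z)\in U(z)\otimes\R$.
There is a countable family of internal functions $\xi$ such that every element of every $U(z)$ has the form $\xi(z)$.
Since $U(z)=U(zk)$ almost surely, Lemma~\ref{lem:popular} shows that almost every $U(z)$ consists of popular values of these functions.
So $\psi$ takes values in a fixed space of countable dimension.
Its coordinates are measurable real functions, and they are constant by \eqref{eqn:mixing}.
\end{proof}

Let $\tau$ be an internal permutation of $Y$.
A section $P$ is \define{$\tau$-polynomial} if the maps $n\mapsto P(\tau^ny)$ are polynomials on $\Z$ of uniformly bounded degree.
Write $\partial_\tau P(y)$ for the derivative at $n=0$.
Then $\partial_\tau P$ is a finite linear combination of the $P\circ\tau^n$, and $P\circ\tau^n=\exp(n\partial_\tau)P$.
Adjoining derivatives, we can extend any finite list of polynomial sections to a row vector $P$ with
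\begin{equation}
\label{eqn:row}
\partial_\tau P=PM,\qquad P\circ\tau=Pe^M
\end{equation}
for a constant nilpotent matrix $M$.
The next lemma is the argument of Furstenberg's proof of the Borel density theorem~\cite{Fur76}.

\begin{lemma}
\label{lem:borel}
Let $M$ be a nilpotent real matrix and $U(y)$ a measurable family of subspaces with $U(\tau y)=e^{-M}U(y)$.
Then $U(\tau y)=U(y)$ and $MU(y)\subset U(y)$ almost everywhere.
\end{lemma}
\begin{proof}
The Pl\"ucker coordinates of $e^{-nM}U(y)$ are polynomials in $n$, so $U(\tau^ny)$ converges to a subspace fixed by $e^M$.
By Poincar\'e recurrence the limit is $U(y)$ for almost every $y$.
\end{proof}

\begin{definition}
A section $\phi$ is \define{$\tau$-tame} if it is a countable, pointwise finite sum $\sum_ib_iP_i$ with $b_i$ measurable and $P_i$ $\tau$-polynomial.
Its \define{derivative} is $\partial_\tau\phi=\sum_ib_i\,\partial_\tau P_i$.
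\end{definition}

\begin{lemma}
\label{lem:derivative}
The derivative is well defined.
It is linear over the measurable real functions, and commutes with every internal permutation that commutes with $\tau$.
\end{lemma}
\begin{proof}
It suffices to show that $\sum b_iP_i=0$ implies $\sum b_i\,\partial_\tau P_i=0$.
After multiplying by indicator functions we may assume that the sum is finite, and write it as $Pb$ with $P$ as in \eqref{eqn:row}.
Lemma~\ref{lem:borel} applies to $U(y)=\ker P(y)$ and gives $PMb=0$.
\end{proof}

\begin{proposition}
\label{prop:equalDerivatives}
Let $\sigma,\tau$ be commuting internal permutations of $Y$.
Let $\phi:Y\to\hR$ be a section that is tame for both, with $\partial_\sigma\phi=\partial_\tau\phi$.
Suppose that $\haar(S)>0$ and that the values of $1_S\phi$ on any orbit of $\sigma$ or of $\tau$ generate a finitely generated group.
Then there is $n\ge1$ such that, for a positive measure set of $y\in S$, we have $\sigma^n\tau^{-n}y\in S$ and $\phi(\sigma^n\tau^{-n}y)=\phi(y)$.
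\end{proposition}
\begin{proof}
Let $\mathscr{M}$ be the space of sections lying pointwise in the span of the $\phi\circ\sigma^n$.
By Lemma~\ref{lem:derivative} they are tame for $\sigma$ and $\tau$, and $\partial_\sigma=\partial_\tau$ on $\mathscr{M}$.

Shrinking $S$, we may write $1_S\phi=Pb$ with $b$ bounded and $P$ satisfying \eqref{eqn:row} for $\sigma$.
Let $U(y)$ be the span of the vectors $e^{nM}b(\sigma^ny)$ and let $\Pi(y)$ be the orthogonal projection onto it.
By Lemma~\ref{lem:borel}, $\Pi$ is $\sigma$-invariant, so the entries $P_i$ of $P\Pi$ are $\sigma$-polynomial.
They lie in $\mathscr{M}$, because $P(y)e^{nM}b(\sigma^ny)=(1_S\phi)(\sigma^ny)$, and we still have $1_S\phi=\sum_ib_iP_i$.

Write $P_i=\sum_jb_{ij}Q_{ij}$ with $Q_{ij}$ $\tau$-polynomial.
All $\sigma$-derivatives of $P_i$ lie in $\mathscr{M}$, so
\[
P_i\circ\sigma^n=\exp(n\partial_\sigma)P_i=\exp(n\partial_\tau)P_i=\sum_jb_{ij}\cdot Q_{ij}\circ\tau^n.
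\]
Therefore
\begin{equation}
\label{eqn:bounded}
(1_S\phi)(\sigma^n\tau^{-n}y)=\sum_{i,j}b_i(\sigma^n\tau^{-n}y)\,b_{ij}(\tau^{-n}y)\,Q_{ij}(y).
\end{equation}
For large $J$ there is a set $E$ of measure greater than $1-\haar(S)/2$ at whose points $y$ three things hold: all $|b_{ij}(y)|\le J$; $b_{ij}(y)=0$ for $j>J$; and the values $(1_S\phi)(\sigma^ly)$ with $|l|\le J$ generate the same group as those with $l\in\Z$.
For a positive measure set of $y$ there are infinitely many $n$ with $\sigma^n\tau^{-n}y\in S$ and $\tau^{-n}y\in E$.
For these $n$ the values \eqref{eqn:bounded} lie in a bounded subset of a finite-dimensional space.
They also lie in the group generated by the values of $1_S\phi$ on the $\tau$-orbits of the points $\sigma^ly$ with $|l|\le J$.
This is a finitely generated subgroup of $\hR$, so it is discrete in its real span.
Hence two of the values coincide, which gives the result.
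\end{proof}

\section{Approximate polynomials}
\label{sec:approximate}

Fix $s\ge1$.
A real function $f$ on a subset of a finite abelian group $H$ is an \define{approximate polynomial} of degree $s$ and parameter $\epsilon$ if, for at least a proportion $\epsilon$ of $(x,n)\in H\times H^{s+1}$, the sum $\sum_{\omega\in\{0,1\}^{s+1}}(-1)^{|\omega|}f(x+\omega\cdot n)$ is defined and vanishes.
We use the following qualitative form of a theorem of Manners.
For background on filtered nilmanifolds and polynomial sequences see \cite{GTZ12}.

\begin{theorem}[{\cite[Theorem~1.3.3]{Man18}}]
\label{thm:manners}
Given $s$ and $\epsilon$ there are $\eta>0$ and finitely many filtered nilmanifolds $N/\Gamma$, each with a compact subset of $N$, with the following property.
If $q$ is a large prime, then every approximate polynomial of degree $s$ and parameter $\epsilon$ on a subset of $\Z/q\Z$ agrees at $\eta q$ points with a function $F\circ\rho$, where for one of these nilmanifolds
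\begin{enumerate}
\item $\rho$ takes values in the compact set, and $\rho(n)\Gamma=p(n)\Gamma$ for a polynomial sequence $p:\Z\to N$;
\item $F:N\to\R$ is a polynomial map of degree $s$, so that its composition with any polynomial map $\Z^l\to N$ is an ordinary polynomial of degree at most $s$.
\end{enumerate}
\end{theorem}

Here $N$ is connected and simply connected, its filtration $(N_i)$ is rational, and polynomial maps into $N$ are adapted to the filtration.

\begin{definition}
\label{def:everywhere}
Let $X\subset G$ be an internal set of positive measure.
An internal function $\xi:X\to\hR$ is \define{approximately polynomial in every direction} if there is $g\in G$ such that $X$ and $\xi$ are invariant under $z\mapsto gz$ and the following holds.
For every internal $X'=gX'\subset X$ of positive measure and every $v\in G$, a positive measure set of $(z,n)\in G\times K^{s+1}$ satisfies
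\begin{equation}
\label{eqn:respected}
zv^{\omega\cdot n}\in X'\text{ for all }\omega\in\{0,1\}^{s+1},\qquad\sum_\omega(-1)^{|\omega|}\xi(zv^{\omega\cdot n})=0.
\end{equation}
\end{definition}

Fix such a $\xi$ for this section and the next.
For $u\in G$ with conjugacy class $u^G$, let $\tau$ be the permutation $(z,v)\mapsto(zv,v)$ of $G\times u^G$.
We regard $\xi$ as a function of the first coordinate.

\begin{definition}
A measurable set $B\subset X\times u^G$ is a \define{cell} if
\begin{enumerate}
\item[(a)] on $B$, the function $\xi$ lies pointwise in the span of finitely many $\tau$-polynomial sections;
\item[(b)] there is $R$ such that the values of $\xi$ on the intersection of $B$ with any orbit generate a group with at most $R$ generators;
\item[(c)] whenever $r\ge1$ and $\tau^{jr}y\in B$ for all $|j|\le2s+1$, the values $\xi(\tau^{jr}y)$ are given by a polynomial in $j$ of degree at most $s$.
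\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:cells}
For every $u\in G$, countably many cells cover almost all of $X\times u^G$.
\end{proposition}
\begin{proof}
Every internal cycle of $\tau$ has length $o$, the order of $u$.
If $o$ is finite, we can use internal sets that meet each cycle at most once.
So let $o$ be infinite, and choose a countable union of cells of the largest possible measure.
Left translation by $g^n$, $n\in K$, takes cells to cells, so it preserves this union up to a null set.
The remainder of $X\times u^G$ therefore agrees, up to a null set, with an internal set $Y'$ that is invariant under left translation by $g$.
Supposing that $\haar(Y')>0$, we will find a cell of positive measure in $Y'$.

By Definition~\ref{def:everywhere} there is $\epsilon>0$ such that $\xi|_{Y'}$ is an approximate polynomial of parameter $\epsilon$ on a positive proportion of the cycles.
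Given such a cycle, repeat it periodically along $\{0,\dots,q-1\}$ for a prime $q>2(s+2)o$.
Counting only cubes that do not wrap around, we obtain an approximate polynomial on $\Z/q\Z$ of parameter $\epsilon(2s+4)^{-s-2}$.
Apply Theorem~\ref{thm:manners}, choose an interval of length $o$ in which the set of agreement has density at least $\eta/2$, and identify that interval with the cycle.
Keeping a positive proportion of the cycles, we may assume that $N/\Gamma$ is always the same.
Discard the points at finite distance from the ends of the intervals, which form an invariant null set.
On what remains $\rho(y)$ is an internal function of $y$, the maps $F$ and $p$ depend internally on the cycle, and $\xi=F\circ\rho$ on a set $B\subset Y'$ of positive measure.

Let $\gamma:\R^l\to N$ be Mal'cev coordinates adapted to the filtration, with $\gamma(\Z^l)=\Gamma$.
Fix $y$ and shift $p$ so that $y$ corresponds to $0$.
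Since $\Gamma\cap N_i$ is cocompact in $N_i$, we can multiply $p$ on the right by a polynomial sequence in ${}^*\Gamma$ so as to make its Taylor coefficients bounded.
Then
\begin{equation}
\label{eqn:lift}
\rho(\tau^jy)\in p(j)\Gamma\qquad(j\in\Z)
\end{equation}
with $\Gamma$ the standard lattice.
Now $F(p(j)\gamma(t))$ is a polynomial of degree at most $s$ in $(j,t)\in\Z^{1+l}$.
The values of $F\circ\rho$ on the orbit lie in the group generated by its coefficients, and this proves (b).

For (a), extend the polynomial $t\mapsto F(\rho(y)\gamma(t))$ from $\Z^l$ to $\R^l$, using the real structure of $\V$.
This gives a polynomial $F_y:N\to\V$.
Expand
\begin{equation}
\label{eqn:linearize}
F_y(\st(\rho(y))^{-1}a)=\sum_im_i(a)P_i(y)\qquad(a\in N)
\end{equation}
in monomials $m_i$.
The $P_i$, extended by zero, are sections, and $F(\rho(y))=\sum_im_i(\st\rho(y))P_i(y)$.
Replacing $\rho(y)$ by $\rho(y)\gamma_0$ with $\gamma_0\in\Gamma$ replaces $F_y$ by $F_y(\gamma_0\,\cdot)$, so it does not change \eqref{eqn:linearize}.
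By \eqref{eqn:lift} we may therefore compute $P_i(\tau^jy)$ with $p(j)$ in place of $\rho(\tau^jy)$.
This amounts to substituting the coordinates of $\st(p(j))^{-1}a$ for $t$ in $F(p(j)\gamma(t))$.
The result is a polynomial in $j$ of bounded degree, as required.

Finally, shrink $B$ so that $\rho(B)$ has small diameter.
Let $\rho_0,\dots,\rho_{4s+2}$ be the values of $\rho$ along a progression in $B$, and reparametrize $p$ so that $\rho_j\in p(j)\Gamma$.
Define $a_i$ recursively by $\rho_j=a_0a_1^{\binom j1}\cdots a_j^{\binom jj}$.
For $i\ge1$ the element $a_i$ is close to the identity.
To prove (c) it suffices to show that $a_i\in N_i$ for all $i$, since $j\mapsto\rho_j$ is then a polynomial sequence.
(We omit the stars on $N_i$ and $\Gamma$.)
Suppose this is known for $i<k$, and let $p_k$ be the polynomial sequence with Taylor coefficients $a_0,\dots,a_{k-1}$.
The polynomial sequence $p^{-1}p_k$ takes values in $\Gamma$ at $0,\dots,k-1$, so its value at $k$ lies in $\Gamma N_k$.
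Hence $a_k=p_k(k)^{-1}\rho_k\in\Gamma N_k$.
As $\Gamma N_k/N_k$ is discrete, $a_k\in N_k$.
\end{proof}

\section{Rigidity}
\label{sec:rigidity}

The goal of this section is the following result.

\begin{theorem}
\label{thm:rigidity}
A function that is approximately polynomial in every direction has a popular value.
\end{theorem}

We first pass to a subset of $X$ on which linear relations propagate.
Given $A\subset X$, call a measurable set $E\subset A$ \define{closed in $A$} if, for almost every $(z,v)\in A\times C$,
\[
\xi(z)\in\operatorname{span}_\Q\{\xi(zv^n):n\in\Z,\ zv^n\in E\}\quad\text{implies}\quad z\in E.
\]

\begin{lemma}
\label{lem:atom}
There is an internal $A\subset X$ of positive measure in which every closed set is null or conull.
\end{lemma}
\begin{proof}
Consider sets $S\subset X\times C$ of positive measure and integers $R$ such that the values of $\xi$ on the intersection of $S$ with any orbit span a $\Q$-space of dimension at most $R$.
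They exist by Proposition~\ref{prop:cells}.
Fix such a pair with $R$ minimal.
Let $\mathcal{I}$ be the $\sigma$-algebra of measurable $E\subset X$ such that $1_E(z)=1_E(zv^n)$ for every $n$ and almost every $(z,v)\in S\cap\tau^{-n}S$.
There is $n\ge1$ with $\eta=\haar(S\cap\tau^{-n}S)>0$.
For any finite partition of $X$ into sets $E_i\in\mathcal{I}$, \eqref{eqn:mixing} gives $\sum_i\haar(E_i)^2\ge\eta$.
So $\mathcal{I}$ has an atom $A$, which we may take to be internal.

Let $E$ be closed in $A$ and put $S'=S\cap(E\times C)$.
By minimality of $R$, for almost every $(z,v)\in S'$ the values of $\xi$ on the part of its orbit lying in $S'$ span a space of dimension exactly $R$.
If $(zv^n,v)\in S$, then $\xi(zv^n)$ belongs to this space and $zv^n\in A$, so $zv^n\in E$.
Thus $E\in\mathcal{I}$.
\end{proof}

Put $\tilde A=\{(x,y)\in G^2:xy\in A\}$.
Let $\phi(x,y)=\xi(xy)$ on $\tilde A$, and let $\phi=0$ elsewhere.
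Consider the four families of permutations of $G^2$
\begin{equation}
\label{eqn:four}
(x,y)\mapsto(wx,y),\quad(xw,y),\quad(x,wy),\quad(x,yw)\qquad(w\in G).
\end{equation}

\begin{definition}
Let $\mathscr{D}$ be the real vector space of sections $\psi$ on $G^2$ with the following property.
Whenever $\lambda_1,\dots,\lambda_l$ belong to the same family in \eqref{eqn:four} and $q_1,\dots,q_l\in\Q$, the section $\sum q_i\,\psi\circ\lambda_i$ vanishes almost everywhere on the set where $\sum q_i\,\phi\circ\lambda_i$ vanishes.
\end{definition}

In particular, members of $\mathscr{D}$ vanish outside $\tilde A$.
The map $(x,y)\mapsto(xw,w^{-1}y)$ preserves $\phi$ and normalizes each of the four families.
Hence
\[
(\pi(w)\psi)(x,y)=\psi(xw,w^{-1}y)
\]
defines a representation $\pi$ of $G$ on $\mathscr{D}$.

\begin{lemma}
\label{lem:zeroOne}
If $\psi\in\mathscr{D}$ vanishes on a subset of $\tilde A$ of positive measure, then $\psi=0$.
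\end{lemma}
\begin{proof}
Let $E\subset\tilde A$ be the set where $\psi$ vanishes.
The fourth family in \eqref{eqn:four} and Fubini's theorem show that $\{z:(x,x^{-1}z)\in E\}$ is closed in $A$ for almost every $x$.
Since $v^nz=z(z^{-1}vz)^n$, the first family shows likewise that $\{z:(zy^{-1},y)\in E\}$ is closed for almost every $y$.
By Lemma~\ref{lem:atom} there are measurable $E_1,E_2\subset G$ with
\[
1_E(x,y)=1_{E_1}(x)1_A(xy)=1_{E_2}(y)1_A(xy)
\]
almost everywhere.
As $x$, $y$ and $xy$ are independent, $E_1$ is null or conull.
\end{proof}

\begin{lemma}
\label{lem:unipotent}
There is $W\ge1$ such that $(\pi(u)^W-1)^{2s+1}=0$ for every $u\in G$.
\end{lemma}
\begin{proof}
Let $E(u,r)$ be the internal set of $(x,y)$ such that, for $|j|\le2s+1$, the points $xu^{jr}y$ lie in $A$ and the values $\xi(xu^{jr}y)$ are given by a polynomial in $j$ of degree at most $s$.
For each $u$, some cell meets $A\times u^G$ in a set of positive measure.
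Applying the multiple recurrence theorem~\cite{FK78} to this set and using (c), we find $r\ge1$ with $\haar(E(u,r))>0$.
So $G$ is covered by the countably many internal sets $\{u:\E1_{E(u,r)}\ge1/n\}$, and finitely many values of $r$ suffice.
Let $W$ be their product.

Take $\psi\in\mathscr{D}$ and $\haar(E(u,r))>0$ with $r$ dividing $W$.
For $(x,y)\in E(u,r)$ and $0\le i,j\le2s+1$, the array $\phi(xu^{ir},u^{-jr}y)$ has vanishing differences of order $s+1$ in $i$ and in $j$.
By the second and third families in \eqref{eqn:four}, so does $\psi(xu^{ir},u^{-jr}y)$ for almost every such $(x,y)$.
Its diagonal is then a polynomial of degree at most $2s$.
Thus $(\pi(u)^r-1)^{2s+1}\psi$ vanishes on $E(u,r)$, and it is zero by Lemma~\ref{lem:zeroOne}.
\end{proof}

\begin{proposition}
\label{prop:trivial}
The representation $\pi$ is trivial.
\end{proposition}
\begin{proof}
Put $n=2s+1$ and let $L$ be the real span of the nilpotent operators $\log\pi(u^W)$, $u\in G$.
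If $Y,Y'$ are two of these operators, then so is $e^{tY}Y'e^{-tY}$ for every $t\in\Z$.
This is a polynomial in $t$ with linear coefficient $[Y,Y']$, so $L$ is a Lie algebra.
For such operators $Y_1,\dots,Y_l$, Lemma~\ref{lem:unipotent} gives
\[
\big((e^{t_1Y_1}\cdots e^{t_lY_l})^W-1\big)^n=0
\]
for all integers $t_i$, and hence for all real $t_i$.
Its homogeneous part of degree $n$ shows that $Z^n=0$ for every $Z\in L$.
Consequently $(\operatorname{ad}a)^{3n-1}=0$ for every element $a$ of the Lie algebra $\mathscr{D}\rtimes L$, in which $\mathscr{D}$ is an abelian ideal.
Zelmanov's theorem~\cite{Zel88} states that a Lie algebra of characteristic zero satisfying such an identity is nilpotent.
So there is $l$ with
\begin{equation}
\label{eqn:nilpotent}
(\pi(a_1)-1)\cdots(\pi(a_l)-1)=0\qquad(a_1,\dots,a_l\in C_W).
\end{equation}

Suppose that $\psi\in\mathscr{D}$ and that $(\pi(a)-1)\psi$ is $G$-invariant for every $a\in C_W$.
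Then $\pi(ab)\psi=\pi(ba)\psi$ for all $a,b\in C_W$, so $\psi$ is fixed by $a^{-1}b^{-1}ab$.
By Lemmas~\ref{lem:mixing} and~\ref{lem:invariantSection}, the section $x\mapsto\psi(x,x^{-1}z)$ is constant for almost every $z$.
That is, $\psi$ is itself $G$-invariant.
Applying this $l$ times to \eqref{eqn:nilpotent} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Put $\sigma(x,y)=(xh,y)$ and $\sigma'(x,y)=(x,hy)$.
The measure-preserving map
\[
\kappa:G^2\to G\times C,\qquad\kappa(x,y)=(xy,y^{-1}hy)
\]
satisfies $\kappa\sigma=\kappa\sigma'=\tau\kappa$.
By Proposition~\ref{prop:cells}, $1_A\xi$ is $\tau$-tame on $G\times C$.
So $\phi$ is tame for $\sigma$ and for $\sigma'$, with a common derivative $\psi$.
Each family in \eqref{eqn:four} commutes with at least one of $\sigma$ and $\sigma'$, so $\psi\in\mathscr{D}$ by Lemma~\ref{lem:derivative}.

Fix $w\in G$ and put $\phi_w(x,y)=\phi(x,wy)=\phi(xw,y)$.
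By Lemma~\ref{lem:derivative} and Proposition~\ref{prop:trivial},
\[
\partial_\sigma\phi_w(x,y)=\psi(x,wy)=\psi(xw,y)=\partial_{\sigma'}\phi_w(x,y).
\]
Choose cells $B,B'\subset X\times C$ for which
\[
S=\{(x,y):xwy\in A,\ \kappa(x,wy)\in B,\ \kappa(xw,y)\in B'\}
\]
has positive measure.
By (b), Proposition~\ref{prop:equalDerivatives} applies to $\phi_w$ and $S$.
As $w$ was arbitrary, there is $n\ge1$ such that $\xi(xh^nwh^{-n}y)$ and $\xi(xwy)$ are defined and equal for a positive measure set of $(x,y,w)$.
Now
\[
xh^nwh^{-n}y=zk,\qquad z=xwy,\qquad k=(wy)^{-1}h^n(wy)\cdot y^{-1}h^{-n}y.
\]
The element $k$ is independent of $z$ and is mixing by Lemma~\ref{lem:mixing}.
Lemma~\ref{lem:popular} provides the popular value.
\end{proof}

\section{Constancy of cube correlations}
\label{sec:constancy}

We now prove Theorem~\ref{thm:constant}.
Fix $d\ge1$, put $s=2^d-1$, and write $e(\theta)=e^{2\pi i\theta}$.
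For an internal function $\psi$ on $G$ define the Gowers norms along right translation by $v$ through
\[
\|\psi\|_{k,v}^{2^k}=\E_{z\in G}\E_{n\in K^k}\prod_{\omega\in\{0,1\}^k}\mathcal{C}^{|\omega|}\psi(zv^{\omega\cdot n}),
\]
where $\mathcal{C}$ is complex conjugation.
Define $\|\psi\|'_{k,g}$ in the same way with $g^{\omega\cdot n}z$ in place of $zv^{\omega\cdot n}$.
Let $\mathscr{A}$ consist of the finite linear combinations, with bounded coefficients, of internal cube correlations of dimension $d$.

\begin{lemma}
\label{lem:dual}
The space $\mathscr{A}$ contains the constants and is closed under products and under left and right translations.
For each $F\in\mathscr{A}$ there is $M\in\R$ such that $|\E F\overline\psi|\le M\|\psi\|_{s+1,v}$ for all internal $\psi$ and all $v\in G$.
\end{lemma}
\begin{proof}
Products of correlations are correlations on product spaces.
A left translation can be absorbed into the $f_I$.
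A right translation is a left translation composed with an inner automorphism, and the latter can be absorbed into the actions.

For the inequality let $F=\corr$ be as in \eqref{eqn:correlation}.
In $\E_z\corr(z)\overline{\psi(z)}$ replace $z$ by $zv^n$, where $n=\sum_In_I$, and average over the $2^d$ variables $n_I\in K$.
Then compose the integrand with the measure-preserving map $\prod_IT_I^{v^{-n_I}}$.
Since the maps $T_I^v$ commute, the factor containing $f_I$ no longer depends on $n_I$.
One application of the Cauchy--Schwarz inequality for each $I$ gives the bound with $M=1$.
\end{proof}

\begin{proposition}
\label{prop:lowering}
Let $F\in\mathscr{A}$ and $g\in G$.
If $\E_{n\in K}|\E_zF(z)F(g^nz)|^2\approx0$, then $\|F\|'_{2,g}\approx0$.
\end{proposition}
\begin{proof}
For $\theta\in{}^*[0,1)$ a multiple of $1/|G|$, put $\hat F(z,\theta)=\E_{n\in K}F(g^nz)e(-n\theta)$.
Then $\hat F(gz,\theta)=e(\theta)\hat F(z,\theta)$ and $(\|F\|'_{2,g})^4=\E_z\sum_\theta|\hat F(z,\theta)|^4$.
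Suppose that this is not infinitesimal.
By Parseval's identity there are $\eta>0$, an internal set $X$ of positive measure and an internal function $\xi$ on $X$, both invariant under $z\mapsto gz$, with $|\hat F(z,\xi(z))|\ge\eta$ on $X$.

We claim that $\xi$ is approximately polynomial in every direction.
Let $X'$ and $v$ be as in Definition~\ref{def:everywhere}, and put $\psi(z)=1_{X'}(z)\hat F(z,\xi(z))$.
Then $\E F\overline\psi=\E|\psi|^2\not\approx0$, so $\|\psi\|_{s+1,v}\not\approx0$ by Lemma~\ref{lem:dual}.
In the definition of this norm replace $z$ by $g^mz$ and average over $m\in K$.
Only those $(z,n)$ survive for which all vertices lie in $X'$ and the sum in \eqref{eqn:respected} is an integer.
The sum is bounded, so it equals one integer $j$ on a set of positive measure.
Write it as $\Sigma(z,n')-\Sigma(zv^m,n')$, where $n=(n',m)$ and $\Sigma$ is the alternating sum over a face.
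By the Cauchy--Schwarz inequality, $\Sigma(zv^m,n')=\Sigma(zv^{m'},n')$, with all vertices in $X'$, for a positive measure set of $(z,n',m,m')$.
After a change of variables this is \eqref{eqn:respected}.

By Theorem~\ref{thm:rigidity}, $\xi$ has a popular value $\theta$.
Then
\[
\E_ne(-n\theta)\E_zF(z)F(g^nz)=\E_z|\hat F(z,\theta)|^2\not\approx0,
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Taking the ultraproduct of a sequence of counterexamples, we see that it suffices to prove $\E f^2\approx0$ for every $f\in\mathscr{A}$ with $\E f\approx0$.
Since $g^nz=z(z^{-1}gz)^n$, we may define
\[
N_k(f)=\E_{v\in C}\|f\|_{k,v}^{2^k}=\E_{g\in C}(\|f\|'_{k,g})^{2^k}.
\]
We show by induction on $k$ that $N_k(f)\approx0$ for all such $f$.
The case $k=s+1$, together with Lemma~\ref{lem:dual} for $F=\psi=f$, then finishes the proof.

For every $J\ge1$ we have
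\[
N_1(f)\le\E_{g\in C}\E_z\Big|\frac1J\sum_{j=1}^Jf(g^jz)\Big|^2\approx\frac1J\,\E f^2
\]
by Proposition~\ref{prop:class}, so $N_1(f)\approx0$.
Let $k\ge2$.
For $g\in C$ and $n\in K^{k-2}$ put $F_{g,n}(z)=\prod_{\omega\in\{0,1\}^{k-2}}f(g^{\omega\cdot n}z)$, and for $y\in G$ put $f_y(z)=f(z)f(zy)$.
All of these functions lie in $\mathscr{A}$, and $\E f_y\approx0$ for almost every $y$ by \eqref{eqn:gowers}.
The induction hypothesis gives
\[
\E_{g,n}\E_{m\in K}|\E_zF_{g,n}(z)F_{g,n}(g^mz)|^2=\E_yN_{k-1}(f_y)\approx0.
\]
So Proposition~\ref{prop:lowering} applies for almost every $(g,n)$, and $N_k(f)=\E_{g,n}(\|F_{g,n}\|'_{2,g})^4\approx0$.
\end{proof}

\section{Combinatorial results}
\label{sec:combinatorics}

In this section all groups are finite.
The lower bound in Theorem~\ref{thm:mean} comes from applying abelian recurrence several times, in directions that need not commute.

\begin{lemma}
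\label{lem:open}
For every $d$ and $\alpha>0$ there are $R$ and $\beta>0$ with the following property.
If $\corr$ is a cube correlation of indicator functions on a group $G$, and $\corr(g)\ge\alpha$, then for every $u\in G$ there is $1\le r\le R$ with $\corr(gu^r)\ge\beta$.
\end{lemma}
\begin{proof}
By the multidimensional Szemer\'edi theorem~\cite{FK78} there is $R$ such that every subset of $\{1,\dots,R\}^d$ of density at least $\alpha/2$ contains a set $n+r\{0,1\}^d$ with $r\ge1$.
The set $E=\bigcap_I\{f_I\circ T_I^g=1\}$ has measure at least $\alpha$.
So the points $x\in\Omega$ for which $\{n:T_1^{u^{n_1}}\cdots T_d^{u^{n_d}}x\in E\}$ has density at least $\alpha/2$ in $\{1,\dots,R\}^d$ form a set of measure at least $\alpha/2$.
Pigeonholing in $(n,r)$, we obtain $r\le R$ with
\[
\corr(gu^r)\ge\mu\Big(\bigcap_I(T_I^{u^r})^{-1}E\Big)\ge\frac{\alpha}{2R^{d+1}}.\qedhere
\]
\end{proof}

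\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $Z$ be the centre of $G$.
Three applications of Lemma~\ref{lem:open} give $R$ and $\beta>0$, depending only on $d$ and $\alpha$, such that
\[
\sum_{1\le r_1,r_2,r_3\le R}\corr(g_0u_1^{r_1}u_2^{r_2}z^{r_3})\ge\beta
\]
for all $u_1,u_2\in G$ and $z\in Z$.
The Schur multiplier of a finite simple group is generated by two elements, so $z\mapsto z^{r_3}$ is at most $R^2$-to-one on $Z$.
Writing $\bar\corr(gZ)=\E_{z\in Z}\corr(g_0gz)$ and averaging, we get
\[
\beta\le R^3\sum_{1\le r_1,r_2\le R}\E_{u_1,u_2}\bar\corr(u_1^{r_1}u_2^{r_2}Z).
\]
Larsen and Shalev~\cite[Theorem~1.1]{LS16} proved that, for fixed non-zero $r_1,r_2$, the total variation distance between the law of $u_1^{r_1}u_2^{r_2}$ and the uniform measure on a non-abelian finite simple group tends to zero as the order of the group grows.
The order of $G/Z$ tends to infinity with that of $G$.
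Hence $\beta\le R^5(\E\corr+o(1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
Let $T_i$ act on $G^d$ by left multiplication in the $i$-th coordinate, and take $f_I=1_A$ for all $I$.
Then $\corr(g)$ is the proportion of cubes of side $g$ that lie in $A$, and $\corr(1)\ge\alpha$.
By Theorem~\ref{thm:mean} we have $\E\corr\ge2\delta$ for some $\delta=\delta(d,\alpha)>0$.
Jordan's theorem on finite linear groups shows that, for every $D$, all large quasisimple groups are $D$-quasirandom.
So Theorem~\ref{thm:constant} and Chebyshev's inequality give $\corr(g)\ge\delta$ for all but at most $\epsilon|G|$ elements $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cramer}]
For $x\in G^3$ let $v_i\in\F_p^2$ be the first column of $x_i$, and let $\ell$ be the first coordinate on $\F_p^2$.
Put
\[
F_1=\ell(v_1)\det(v_2,v_3),\qquad F_2=\ell(v_2)\det(v_3,v_1),\qquad F_3=\ell(v_3)\det(v_1,v_2).
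\]
Cramer's rule says that $v_1\det(v_2,v_3)+v_2\det(v_3,v_1)+v_3\det(v_1,v_2)=0$.
Applying $\ell\circ g$ yields
\begin{equation}
\label{eqn:cramer}
F_1\circ T_1^g+F_2\circ T_2^g+F_3\circ T_3^g=0
\end{equation}
for every $g$.
Let $f=\frac12-\frac16\sum_j\cos(2\pi F_j/p)$.
This function takes values in $[0,1]$.
Since $e(\Phi/p)$ has mean $O(1/p)$ for every non-zero trilinear form $\Phi$ in $v_1,v_2,v_3$, the mean of $f$ is $\frac12+O(1/p)$.

Expanding $f\cdot\prod_if\circ T_i^g$ produces the phases
\[
\Phi_0+\Phi_1\circ T_1^g+\Phi_2\circ T_2^g+\Phi_3\circ T_3^g,\qquad\Phi_i\in\{0,\pm F_1,\pm F_2,\pm F_3\}.
\]
Each is a trilinear form whose coefficients are affine in the entries of $g$.
Unless it vanishes for all $2\times2$ matrices $g$, it is non-zero for all but $O(|G|/p)$ elements of $G$.
Suppose that it does vanish for all matrices.
Taking $g=0$ gives $\Phi_0=0$.
Taking $v_2=v_3$ in the kernel of $g$ shows that $\Phi_1$ vanishes whenever $v_2=v_3$, so $\Phi_1=\lambda_1F_1$ with $\lambda_1\in\{0,\pm1\}$.
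Similarly $\Phi_i=\lambda_iF_i$ for $i=2,3$, and taking $g=1$ shows that the $\lambda_i$ are equal.
By \eqref{eqn:cramer} these three phases do vanish.
So for almost every $g$ the mean of $f\cdot\prod_if\circ T_i^g$ is
\[
\frac1{16}+2\cdot\frac12\Big(-\frac1{12}\Big)^3+O(1/p)=\frac1{16}-\frac1{1728}+O(1/p).
\]
Put each $x$ into $A$ independently with probability $f(x)$.
For $g\ne1$ the proportion of corners of side $g$ in $A$ has this mean as its expectation, and has variance $O(|G|^{-3})$.
Chebyshev's inequality and a union bound over $g$ complete the proof.
\end{proof}

The groups in the last proof are a variant of those used by Bryant~\cite{Bry73} and Kleiman~\cite{Kle73} to construct varieties with no finite basis of laws.

\begin{proof}[Proof of Proposition~\ref{prop:noCounting}]
Let $B=\F_2^m$.
Put $\chi_i(b)=1$ if the first non-zero coordinate of $b\in B$ is the $i$-th, and $\chi_i(b)=0$ otherwise.
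Let $P$ be generated by a central involution $z$ and involutions $a_{i,u}$, for $1\le i\le m$ and $u\in B$, subject to
\[
[a_{i,u},a_{j,v}]=z^{\delta_{ij}\chi_i(u+v)}.
\]
This is a central extension of an elementary abelian group by a group of order two, and $B$ acts on it by translating $u$.
For $a\in P$ let $n_{i,u}(a)\in\F_2$ be the exponent of $a_{i,u}$.
Let $G$ be the subgroup of $P\rtimes B$ consisting of the elements $ab$ with $\sum_un_{i,u}(a)=b_i$ for all $i$.

Since $a^2\in\langle z\rangle$ is fixed by $B$, we have $(ab)^4=(aa^b)^2=[a,a^b]=z^t$, where
\[
t=\sum_i\sum_{u,v}n_{i,u}(a)n_{i,v}(a)\chi_i(u+v+b)=\sum_ib_i\chi_i(b)
\]
because the terms with $u\ne v$ cancel in pairs.
The last sum is $1$ whenever $b\ne0$.
So $g^4=z$ for all but $2^{-m}|G|$ elements $g$, and we may take for $A$ any transversal of $\langle z\rangle$.
\end{proof}

\appendix
\section{A mixing conjugacy class}

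We deduce Proposition~\ref{prop:class} from the case of simple groups by the usual reduction to primitive representations.
All groups and representations below are internal.

\begin{proof}[Proof of Proposition~\ref{prop:class}]
Larsen, Shalev and Tiep~\cite[Theorem~6]{LST19} showed that, for fixed $j\ne0$ and a uniform element $g$ of a non-abelian finite simple group, the probability that $|\chi(g^j)|\le\chi(1)^{1/2}$ for all irreducible $\chi$ tends to $1$ with the order of the group.
Since $G$ is perfect, it maps onto the direct product of its quotients by maximal normal subgroups.
We can therefore choose $h$ so that, for every integer $j\ne0$, the element $x=h^j$ satisfies
\begin{equation}
\label{eqn:simpleRatio}
|\chi(x)|/\chi(1)\le D^{-1/2}
\end{equation}
for all non-trivial irreducible characters of all simple quotients.
In particular, $x$ has infinite order in every non-trivial quotient of $G$.

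If a character is induced from a subgroup of a maximal subgroup $M$, its normalized absolute value at $x$ is at most the proportion of fixed points of $x$ on $G/M$.
So it suffices to prove $t(x)\approx0$ when $t$ is the normalized character of a representation $\rho$ that is either
\begin{enumerate}
\item[(i)] a non-trivial primitive permutation representation, or
\item[(ii)] a non-trivial primitive irreducible representation.
\end{enumerate}
We may assume that $\rho$ is faithful.
The centre $Z$ acts by scalars and is trivial in case (i).
Let $N/Z$ be a minimal normal subgroup of $G/Z$.
It is not central in $G/Z$, because $G$ is perfect.
In case (i), $N$ is transitive.
In case (ii), by Clifford's theorem, the restriction of $\rho$ to any normal subgroup is a multiple of a faithful irreducible representation.
For any subgroup $H$, the Cauchy--Schwarz inequality applied to the trace of $\E_{y\in H}\rho(y^{-1}xy)$ gives
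\begin{equation}
\label{eqn:commutatorTrace}
|t(x)|^2\le\E_{y\in H}t(x^{-1}y^{-1}xy).
\end{equation}

Suppose first that $V=N/Z$ is abelian.
Then $t$ vanishes on $N\setminus Z$.
Indeed, in case (i) the group $N$ is regular.
In case (ii) the centre of $N$ is $Z$, so each element of $N\setminus Z$ is conjugate to a non-trivial scalar multiple of itself.
Thus \eqref{eqn:commutatorTrace} gives $|t(x)|^2\le1/b$, where $b=|[V,x]|$.
If $b$ were finite, then $x^{b!}$ would act trivially on $[V,x]$ and on $V/[V,x]$, so $x^{b\cdot b!}$ would act trivially on $V$.
This is impossible.

Suppose next that $N/Z$ is a non-abelian simple group $S$.
Its outer automorphism group is solvable, so $S$ is a direct factor of $G/Z$.
The function $|t|^2$ is the normalized character of the representation $\rho\otimes\bar\rho$ of $G/Z$.
By \eqref{eqn:simpleRatio}, the constituents on which $S$ acts non-trivially contribute at most $D^{-1/2}$ to $|t(x)|^2$.
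The others account for a proportion $\E_{y\in N}|t(y)|^2$ of the dimension.
In case (i) this is at most $1/\dim\rho\le1/D$.
In case (ii) it equals $\theta(1)^{-2}$, where $\theta$ is the irreducible constituent of $\rho|_N$.
This is again at most $1/D$, because $\theta\otimes\bar\theta$ is a non-trivial representation of $S$.

Finally, suppose that $N/Z$ is a product of at least two non-abelian simple groups.
The derived subgroups of their preimages are commuting quasisimple normal subgroups of $N$, which $G$ permutes transitively.
As $x$ has infinite order in this action, it moves infinitely many of them.
So there is an infinite internal set $J$ of them that is disjoint from its image under $x$.
Let $H$ be their product.
Decompose $\rho$ under the commuting groups $H$ and $x^{-1}Hx$.
The orthogonality relations and \eqref{eqn:commutatorTrace} give
\[
|t(x)|^2\le\sum_\theta w_\theta\,\theta(1)^{-2},
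\]
where $w_\theta$ is the proportion of the dimension of $\rho|_H$ taken up by the irreducible $\theta$.
Fix an integer $b$, split $J$ into $b$ infinite parts, and let $H_1,\dots,H_b$ be the corresponding products.
These groups are perfect, so $\theta(1)\ge2^b$ unless $\theta$ is trivial on some $H_i$.
In case (ii) no such $\theta$ occurs, because $H_i$ is normal in $N$.
In case (i) every normal subgroup of $H_i$ is normal in the transitive group $N$, so $H_i$ acts faithfully on each of its orbits.
These orbits are therefore infinite, and the $H_i$-fixed vectors account for an infinitesimal proportion of the dimension.
Hence $\st|t(x)|^2\le4^{-b}$ for every $b$.
\end{proof}

\end{document}
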